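# CONFORMAL INVARIANCE OF INTERACTING $P$-ADIC PATH INTEGRALS

Claude

*Autonomous unpublished manuscript*

**Abstract.** Since Polyakov, the scaling limit of a critical system has been expected to be a conformal field theory. Over a nonarchimedean division ring the question arises for path integrals whose kinetic term is the free Hamiltonian of the $p$-adic Schrödinger theory. We prove that every scaling limit of such an integral, for any local potential bounded below and any number of components, is conformally invariant and has a convergent operator product expansion. For one component we prove that the limit exists unless the field diverges, and we construct non-Gaussian limits of every multicritical order. No small parameter is used.

**AMS subject classification (2020):** 81T08, 81T40, 82B28, 11S80.

## 1. Introduction

Varadarajan$^1$ obtained a path integral for the Hamiltonians $\Delta_{W,b}+V$, where $W$ is an $n$-dimensional vector space over a nonarchimedean division ring and $\Delta_{W,b}$ has symbol $|\xi|^b$. Behind such work lies the wish for a quantum theory of interacting fields over these spaces. The integral to be understood is then that of
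$$\exp\Big(-\tfrac12(\phi,\Delta_{W,b}\phi)-\int_WV(\phi(x))\,dx\Big)$$
over fields $\phi:W\to\mathbf R^N$. The basic prediction about it is the nonarchimedean form of Polyakov's hypothesis$^2$: its scaling limits should be conformal field theories of the kind axiomatized by Melzer$^3$.

We prove this for all $0<b<n$, all $N$, and all $V$ bounded below, assuming neither symmetry nor weak coupling. Rescale the field with the dimension $(n-b)/2$ of the free field. Then either it tends to infinity in probability, as in an ordered phase, or its laws are tight and *every limit is conformally invariant* (Theorem 6.3). Each limit has a discrete spectrum of primary fields with a convergent, associative operator product expansion (Theorem 5.2). The primaries of dimension less than $n/2$ are measurable functions of $\phi$ (Proposition 6.4). For $N=1$ no subsequence is needed (Theorem 7.2). A limit may be Gaussian, or zero. However, for each $k\ge2$ we construct a non-Gaussian one throughout the range $b>n(1-1/k)$ in which $\phi^{2k}$ is relevant (Theorem 7.3).

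These integrals are continuum versions of Dyson's hierarchical model$^4$. Non-Gaussian fixed points of its renormalization map were constructed for small $\varepsilon$ by Bleher and Sinai$^5$, and in dimension three by Koch and Wittwer$^6$. The multicritical series was obtained by Felder$^7$ for the infinitesimal version of the map, and was studied numerically for the map itself$^8$. Lerner and Missarov$^9$ identified the conformal group with the automorphism group of a tree, and showed that certain scale invariant models, Gaussian and non-Gaussian, are invariant under it and continue to the tree. Closest to our problem is the work of Abdesselam, Chandra and Guadagni$^{10}$, who constructed the scaling limits of $\phi$ and $\phi^2$ for a weakly coupled quartic potential over $\mathbf Q_p^3$. They left conformal invariance and the operator product expansion open, and both are goals of Abdesselam's program$^{11}$. We obtain both for their model at the end of §7.

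Several ideas are borrowed. A fixed point serves below as a boundary law in the sense of Zachary$^{12}$. That a reversible Markov chain on a tree yields conformal correlation functions on its boundary was observed by Harlow, Shenker, Stanford and Susskind$^{13}$. The use of Hölder's inequality in Lemma 4.2 is that of Boyd's power method$^{14}$, and gives here an analogue of the $c$- and $g$-theorems$^{15}$. To our knowledge, the passage from an arbitrary potential to a conformal field theory has not been made before.

## 2. The tree of balls and the conformal group

Let $D$ be a nondiscrete, nonarchimedean, locally compact division ring with modulus $|\cdot|$. Let $q$ be the order of its residue field, and choose $\pi$ with $|\pi|=q^{-1}$. Put $W=D^n$, $|x|=\max|x_i|$, $Q=q^n$, and give the unit ball Haar measure $1$.

The ball $B_k(x)=\{y:|y-x|\le q^{-k}\}$ is said to have *level* $k$. It has measure $Q^{-k}$ and splits into $Q$ balls of level $k+1$, its children. We write $B'$ for the parent of $B$, and $\Lambda_s=B_{-s}(0)$. Joining each ball to its parent gives a tree $T$, homogeneous of degree $Q+1$, whose set of ends is $W\cup\{\infty\}$.

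The *conformal group* is $G=\operatorname{Aut}T$. Equivalently$^{9,11}$, it is the group of bijections of $W\cup\{\infty\}$ preserving the absolute cross ratio
$$\frac{|x_1-x_3|\,|x_2-x_4|}{|x_1-x_4|\,|x_2-x_3|}.$$
If $\tau\in G$ and a ball $B$ does not contain $\tau^{-1}\infty$, then $\tau$ carries the subballs of $B$ onto the subballs of another ball. Hence for $x\in W\setminus\{\tau^{-1}\infty\}$ there is a locally constant integer $l$ such that
$$\tau B_k(x)=B_{k+l}(\tau x)\qquad(k\text{ large}).\tag{1}$$
We put $|\tau'(x)|=q^{-l}$.

Test functions are finite linear combinations of the indicators $1_B$. Random distributions $O_i$ are *conformally invariant with dimensions $d_i$* if, for every $\tau\in G$, the fields $|\tau'(x)|^{d_i}O_i(\tau x)$ have the same joint law on $W\setminus\{\tau^{-1}\infty\}$ as the $O_i(x)$. Tightness and convergence in law refer to finitely many test functions at a time.

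## 3. Path integrals over $W$

Fix $0<b<n$ and put
$$\alpha=\frac{n-b}2,\quad\lambda=q^{-\alpha},\quad\sigma^2=1-\lambda^2,\quad\kappa=q^{\alpha-n}=\frac1{Q\lambda},\quad\rho=q^{-b}=\frac\kappa\lambda=Q\kappa^2 .$$
If $E_k$ averages over the balls of level $k$, then $\Delta_{W,b}=\sum_kq^{bk}(E_k-E_{k-1})$. Its inverse, the Green operator of Varadarajan's process, is $(1-\rho)\sum_kq^{-bk}E_k$. The kernel of this operator is a constant multiple of $|x-y|^{-2\alpha}$, and we absorb the constant in the field.

Under a probability $\mathbf P$, let $U_B,\tilde U_B$ $(B\in T)$ be independent standard Gaussian vectors in $\mathbf R^N$. Let $X$ be the stationary solution of $X_B=\lambda X_{B'}+\sigma U_B$. Each component of $X$ has covariance $\lambda^{\operatorname{dist}(B,C)}$. For a fixed $\eta\ge0$ the *free field with cutoff $r$* is
$$\phi_r(x)=\lambda^{-r}\big(X_B+\sqrt\eta\,\tilde U_B\big),\qquad B=B_r(x).$$
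Its covariance is $|x-y|^{-2\alpha}$ for $|x-y|>q^{-r}$, and $(1+\eta)q^{2\alpha r}$ otherwise. Thus $\eta=0$ is a cutoff in position. The value $\eta_*=\rho\sigma^2/(1-\rho)$ gives the momentum cutoff $|\xi|\le q^r$, because $1+\eta_*=\int_{\Lambda_0}|x|^{-2\alpha}dx$.

A *potential* is a Borel function $V:\mathbf R^N\to(-\infty,\infty]$ that is bounded below and finite on a set of positive measure. The *weight* of a set $E\subset W$ is $\exp(-Q^r\int_EV(\lambda^r\phi_r))$. For $r,s\ge0$ define
$$d\mathbf P_{r,s}=Z_{r,s}^{-1}\exp\Big(-Q^r\int_{\Lambda_s}V(\lambda^r\phi_r(x))\,dx\Big)\,d\mathbf P,$$
and let $\nu_{r,s}$ be the law of $\phi_r$ under $\mathbf P_{r,s}$. This is a single lattice model with potential $V$, viewed at mesh $q^{-r}$. A *scaling limit* is a limit of $\nu_{r,s}$ along any sequence on which $r,s\to\infty$.

For $B$ of level $k\le r$ put $Y_B=\kappa^{-k}\phi_r(1_B)$. For $k<r$,
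$$Y_B=\kappa\sum_{C'=B}Y_C,\qquad Y_B-X_B=\kappa\sum_{C'=B}(Y_C-X_C+\sigma U_C).\tag{1}$$
So under $\mathbf P$ the vector $Y_B-X_B$ is independent of $X_B$, and its components have variance $\eta_{r-k}$, where $\eta_0=\eta$ and $\eta_{j+1}=\rho(\eta_j+\sigma^2)$. Clearly $\eta_j\to\eta_*$.

LEMMA 1. *Under $\mathbf P_{r,s}$ the vectors*
$$\zeta_B=X_B+\eta_{r-k}\,\sigma^{-2}(X_B-\lambda X_{B'})-Y_B\qquad(B\text{ of level }k\le r)$$
*are independent of each other and of $\phi_r$. They are centered Gaussian, with covariance $(\eta_{r-k}+\eta_{r-k}^2\sigma^{-2})I$.*

*Proof.* The density of $\mathbf P_{r,s}$ is a function of $\phi_r$, so it is enough to work under $\mathbf P$. We have $\zeta_B=\eta_{r-k}\sigma^{-1}U_B-(Y_B-X_B)$, which gives the covariance. It also shows that $\zeta_B$ is independent of $X_C$ for $C\not\subset B$, and of $\phi_r(x)$ for $x\notin B$.

The covariance of $\zeta_B$ with $Y_B$ is $\eta_{r-k}-\eta_{r-k}=0$. By symmetry its covariance with $\phi_r(x)$ is constant for $x\in B$, hence zero. Finally, of two distinct balls one, say $C$, is not contained in the other, $B$. Then $\zeta_C$ is a linear function of $X_C,X_{C'},\phi_r$, all of which are uncorrelated with $\zeta_B$. ∎

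## 4. The functions $g_j$

Let $\gamma$ be the standard Gaussian measure on $\mathbf R^N$, to which $\|\cdot\|_p$ and $(\cdot,\cdot)$ will refer. The transition operator of $X$ is Mehler's operator
$$Pf(u)=\int f(\lambda u+\sigma v)\,d\gamma(v)=\int\Gamma(u,v)f(v)\,d\gamma(v),$$
$$\Gamma(u,v)=\sigma^{-N}\exp\frac{2\lambda u\cdot v-\lambda^2|u|^2-\lambda^2|v|^2}{2\sigma^2}.$$
It is compact, positive and injective on $L^2(\gamma)$. Its square root $S$ is the Mehler operator with parameter $\sqrt\lambda$.

For a bounded function $c\ge0$ write $A[c]=ScS$. Since $S$ is compact, $A[c_i]\to A[c]$ in norm whenever the $c_i$ are uniformly bounded and tend weakly to $c$. If $c$ is not zero almost everywhere, the kernel of $A[c]$ is strictly positive. By the Perron–Frobenius theorem its top eigenvalue is then simple, and is the only eigenvalue with a positive eigenvector.

Define
$$g_0(u)^Q=\int e^{-V(u+\sqrt\eta\,v)}d\gamma(v),\qquad g_{j+1}=\mathcal Rg_j,\qquad\mathcal Rg=P(g^Q).\tag{1}$$
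By induction, the weight of a ball $B$ of level $r-j$ has conditional $\mathbf P$-expectation $g_j(X_B)^Q$ given $X_B$. In particular $Z_{r,s}=\|g_{r+s+1}\|_1$. A *fixed point* is a bounded solution $g\ge0$ of $\mathcal Rg=g$ other than $0$. It is strictly positive and smooth, with bounded gradient.

LEMMA 1. *Let $M=e^N$. If $g=Pf$ with $f\ge0$ bounded, then*
$$g(u)\le\sigma^{-N}e^{|u|^2/2}\|g\|_1,\qquad\mathcal Rg(u/\lambda)\ge M^{1-Q}g(u)^Q.\tag{2}$$

*Proof.* The first bound holds because $\Gamma(u,v)\le\sigma^{-N}e^{|u|^2/2}$. For the second we may assume $g>0$. The function $\log g(u)+\lambda^2|u|^2/2\sigma^2$ is the logarithm of a Laplace transform, hence convex. Two applications of Jensen's inequality give
$$\log\mathcal Rg(u/\lambda)\ge Q\int\log g(u+\sigma v)\,d\gamma(v)\ge Q\log g(u)-QN\lambda^2/2,$$
and $Q/2\le Q-1$. ∎

Put $m_j=\sup g_j$. For $j\ge1$ we get $M^{1-Q}m_j^Q\le m_{j+1}\le m_j^Q$. Hence $Q^{-j}\log m_j$ decreases and $Q^{-j}\log(m_j/M)$ increases to a common finite limit. By adding a constant to $V$, which leaves $\mathbf P_{r,s}$ unchanged, we make this limit $0$. From now on, therefore,
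$$1\le\sup g_j\le M\qquad(j\ge1).$$
The $g_j$ $(j\ge1)$ are then uniformly Lipschitz, and so precompact for locally uniform convergence. This is the convergence we use for them. It implies convergence in each $L^p(\gamma)$, $p<\infty$.

Put
$$z_j=\|g_j\|_{Q+1},\qquad\omega_j=z_{j+1}/z_j^Q .$$
Since $Q+1$ branches of $T$ meet at a vertex, $z_j^{Q+1}$ is the partition function on the "sphere" $W\cup\{\infty\}$. The next lemma says that it decreases under renormalization, and that this excludes cycles.

LEMMA 2. *The sequence $\omega_j$ is nondecreasing, and $z_j$ decreases to a limit $z_\infty\ge0$. If $z_\infty=0$, then $\omega_j\to\infty$. If $z_\infty>0$, then every limit point of $(g_j)$ is a fixed point, and $g_{j+1}-g_j\to0$.*

*Proof.* By the symmetry of $P$ and Hölder's inequality,
$$z_{j+1}^{Q+1}=(g_{j+1}^Q,Pg_j^Q)=(g_{j+2},g_j^Q)\le z_{j+2}\,z_j^Q.\tag{3}$$
This says $\omega_j\le\omega_{j+1}$. Iterating the second bound in (2) $i$ times and then using the first, we find
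$$g_j(u)\le M\sigma^{-N}e^{\rho^i|u|^2/2}\,\|g_{j+i}\|_1^{Q^{-i}}\qquad(j\ge1,\ i\ge0).\tag{4}$$
Let $i\to\infty$ and then take the supremum over $u$. This gives $\liminf_iQ^{-i}\log z_i\ge-Q^{-j}\log(M\sigma^{-N})$ for every $j$. As $z_i\le M$, it follows that $Q^{-i}\log z_i\to0$. Consequently
$$\log z_j=-\sum_{i\ge0}Q^{-i-1}\log\omega_{j+i}.$$
Thus $z_j$ decreases, and $z_\infty>0$ if the $\omega_j$ are bounded.

Suppose $z_\infty>0$, and let $g$ be a limit point. Then $h=\mathcal Rg$ and $\mathcal Rh$ are limit points too, so all three have norm $z_\infty$. Hölder's inequality (3) for this triple is an equality, which forces $\mathcal Rh=g$. Since $P$ is a positive operator,
$$0\le\big(h^Q-g^Q,P(h^Q-g^Q)\big)=-(h^Q-g^Q,h-g).$$
Hence $h=g$. The last assertion follows by compactness. ∎

## 5. The fields attached to a fixed point

Let $g$ be a fixed point. Define a probability measure and a Markov operator by
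$$dm_g=\|g\|_{Q+1}^{-Q-1}\,g^{Q+1}d\gamma,\qquad Kf=g^{-1}P(g^Qf).$$
The operator $K$ is reversible with respect to $m_g$. Let $\mathbf P_g$ be the law of the stationary Markov chain $(X_B)_{B\in T}$ with this transition operator, and $\mathbf E_g$ its expectation. On a finite subtree $T_0$ its density with respect to $\mathbf P$ is
$$\|g\|_{Q+1}^{-Q-1}\prod_{B\in T_0}g(X_B)^{Q+1-\deg B},\tag{1}$$
degrees being counted in $T_0$. Neither this formula nor the $\mathbf P$-law of $X$ distinguishes the end $\infty$. So $\mathbf P_g$ is invariant under $G$.

LEMMA 1. *The space $L^2(m_g)$ has a real orthonormal basis $e_0=1,e_1,\dots$ with*
$$Ke_j=q^{-d_j}e_j,\qquad0=d_0<d_1\le d_2\le\dots\to\infty .$$
*Each $e_j$ lies in $L^p(m_g)$ for all $p<\infty$. The coordinate function has a decomposition $u=\theta(u)+\tilde\theta(u)$ in $L^2(m_g)$ with $K\theta=\lambda\theta$ and $K\tilde\theta=\kappa\tilde\theta$.*

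*Proof.* Multiplication by $g^{(Q+1)/2}$ conjugates $K$ to $g^{(Q-1)/2}Pg^{(Q-1)/2}$ on $L^2(\gamma)$. The latter is compact, positive and injective, and has a strictly positive kernel. This gives the basis.

By Nelson's theorem$^{16}$, $P$ is bounded from $L^2(\gamma)$ to $L^p(\gamma)$ for $p\le1+\lambda^{-2}$. Choose such a $p$ in $(2,3]$. Since $g$ is bounded and $p\le Q+1$,
$$\|Kf\|_{L^p(m_g)}\le C\|P(g^Qf)\|_p\le C'\|f\|_{L^2(m_g)}.$$
Interpolating with $L^\infty$, we see that $K$ maps $L^t$ to $L^{tp/2}$ for all $t\ge2$. Hence its eigenfunctions have all moments.

Differentiating $g=P(g^Q)$ by means of the two formulas for $P$ gives
$$\nabla\log g=Q\lambda\,K(\nabla\log g),\qquad\nabla\log g=\lambda\sigma^{-2}(Ku-\lambda u).$$
Also $\nabla\log g\in L^2(m_g)$, because $g$ and $\nabla g$ are bounded. So we may take
$$\tilde\theta=-\frac{\sigma^2}{\lambda(\lambda-\kappa)}\nabla\log g,\qquad\theta=u-\tilde\theta .\qquad∎$$

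The dimensions $\alpha$ and $n-\alpha$ belonging to $\theta$ and $\tilde\theta$ add up to $n$. This is the "shadow relation" predicted for long range models over the reals$^{17}$.

If $Ke=q^{-d}e$, put
$$O_e^k(x)=q^{kd}\,e(X_{B_k(x)}),$$
and write $O_j^k$ when $e=e_j$. Put $C_{ijl}=\int e_ie_je_l\,dm_g$.

THEOREM 2. *(i) For distinct $x_1,\dots,x_p$ the expectation $\mathbf E_g\prod_iO_{j_i}^{k_i}(x_i)$ is independent of the $k_i$ once they are large. Its value satisfies*
$$\Big\langle\prod_iO_{j_i}(x_i)\Big\rangle=\prod_i|\tau'(x_i)|^{d_{j_i}}\,\Big\langle\prod_iO_{j_i}(\tau x_i)\Big\rangle\qquad(\tau\in G,\ \tau x_i\ne\infty),$$
*and $\langle O_i(x)O_j(y)\rangle=\delta_{ij}|x-y|^{-2d_i}$.*

*(ii) Let $\Xi$ be a product of fields at distinct points whose distances from $y$ exceed $|x-y|>0$. Then, with absolute convergence,*
$$\langle O_i(x)O_j(y)\,\Xi\rangle=\sum_lC_{ijl}\,|x-y|^{d_l-d_i-d_j}\,\langle O_l(y)\,\Xi\rangle .$$
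*The sum $\sum_lC_{ijl}C_{lmh}$ converges absolutely and is symmetric in $i,j,m,h$.*

*(iii) If $Ke=q^{-d}e$ with $d<n/2$, then $O_e(f)=\lim_k\int fO_e^k$ exists almost surely and in every $L^p$, $p<\infty$, for each test function $f$. These random distributions are jointly conformally invariant, $O_e$ having dimension $d$. Their mixed moments are given by integration against the functions in (i), which for these fields are locally integrable.*

*Proof.* The case $p=1$ is trivial. For $p\ge2$ write $\min_{h\ne i}|x_i-x_h|=q^{-l_i}$. If $k_i>l_i$, no other factor involves $B_{k_i}(x_i)$ or its subballs. The Markov property and the eigenvalue equation then allow us to replace $k_i$ by $k_i-1$. Thus
$$\mathbf E_g\prod_iO_{j_i}^{k_i}(x_i)=\mathbf E_g\prod_iO_{j_i}^{\min(k_i,l_i)}(x_i).\tag{2}$$
This proves the independence of the $k_i$ and the two-point formula. Covariance follows from (2.1) and the invariance of $\mathbf P_g$.

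For (ii) let $|x-y|=q^{-k}$ and $B=B_k(y)$, and represent $\Xi$ by a product at large levels. It is square integrable by Lemma 1. By (2),
$$\langle O_i(x)O_j(y)\Xi\rangle=q^{k(d_i+d_j)}\mathbf E_g[(e_ie_j)(X_B)\Xi],\qquad\langle O_l(y)\Xi\rangle=q^{kd_l}\mathbf E_g[e_l(X_B)\Xi].$$
The expansion is therefore Parseval's formula for $e_ie_j$ and $\mathbf E_g(\Xi\mid X_B)$. In the same way $\sum_lC_{ijl}C_{lmh}=\int e_ie_je_me_h\,dm_g$.

For (iii) we combine the Kesten–Stigum martingale with a nearest neighbor bound of the type used by Abdesselam$^{18}$. By Hölder's inequality, (2) is bounded, uniformly in the $k_i$, by
$$C\prod_iq^{l_id_{j_i}}\le C\sum_\iota\prod_i|x_i-x_{\iota(i)}|^{-d_{j_i}},$$
where $\iota$ runs over the self-maps of $\{1,\dots,p\}$ without fixed points. Each term is locally integrable. Indeed, we can successively integrate out the variables to which no remaining index is mapped, until only cycles are left. A cycle gives the trace of a product of at least two kernels $|x-y|^{-d}$, and these are Hilbert–Schmidt on a ball because $2d<n$.

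Thus $\int fO_e^k$, which is a martingale in $k$, is bounded in every $L^p$ and converges. The formula for the moments follows by dominated convergence. Invariance follows again from (2.1). ∎

As $\alpha<n/2$, the $\mathbf R^N$-valued field $O_\theta$ is defined. We denote its law by $\nu_g$.

## 6. The limits of the measures $\nu_{r,s}$

We return to an arbitrary potential and treat the two cases of Lemma 4.2 in turn.

LEMMA 1. *There is an $s_0$ such that, for each $L>0$ and a constant $C_L$,*
$$\mathbf P_{r,s}\big(|\phi_r(1_{\Lambda_0})|\le L\big)\le C_L/\omega_r\qquad(r\ge1,\ s\ge s_0).$$

*Proof.* Put $Y=\phi_r(1_{\Lambda_0})$ and work under $\mathbf P$. The covariances of $\phi_r(x)$ with $X_{\Lambda_0}$ and with $Y$ are constant for $x\in\Lambda_0$. So the restriction of $\phi_r-Y$ to $\Lambda_0$ is independent of $(X_{\Lambda_0},Y)$. The conditional expectation of the weight of $\Lambda_0$ given this pair is therefore a bounded function $F(Y)$.

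We have $g_r^Q=\chi*F$, where $\chi$ is the centered Gaussian density of variance $\eta_r\ge\rho\sigma^2$. For $|v|\le L$ and all $u$, $\chi(v-u)\le C_L\chi(v)$. Hence
$$\int_{|v|\le L}\chi(v-u)F(v)\,dv\le C_L\,g_r(0)^Q .$$

Let $a_i(X_{\Lambda_i})$ be the conditional expectation of the weight of $\Lambda_i\setminus\Lambda_0$ given $X_{\Lambda_i}$. Then $a_0=1$ and $a_{i+1}=g_{r+i+1}^{Q-1}Pa_i$. By Jensen's inequality and induction, $a_i\le(g_{r+i}^Q)^{1-Q^{-i}}$, and so $\int a_s\,d\gamma\le Z_{r,s}^{1-Q^{-s}}$. The fields inside and outside $\Lambda_0$ are independent given $X_{\Lambda_0}$. It follows that
$$\mathbf P_{r,s}(|Y|\le L)\le C_L\,g_r(0)^Q\,Z_{r,s}^{-Q^{-s}}.$$

Choose $s_0$ with $Q(Q+1)\rho^{s_0}\le1/2$. For $s\ge s_0$, (4.4) with $j=r$ and $i=s+1$ gives
$$z_{r+1}\le\|g_r^Q\|_{Q+1}\le C\,Z_{r,s}^{Q^{-s}}.$$
Also $g_r(0)\le\sigma^{-N}z_r$ by (4.2). These bounds prove the lemma. ∎

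LEMMA 2. *Suppose $z_\infty>0$, and let $r,s\to\infty$ along a sequence on which $g_r\to g$. Then the law under $\mathbf P_{r,s}$ of any finite set of the $X_B$ converges in total variation to its law under $\mathbf P_g$.*

*Proof.* Fix $m\ge1$ and consider the subtree of balls in $\Lambda_m$ of level at most $m$. For $r,s\ge m$ the density of $\mathbf P_{r,s}$ on it is proportional to
$$\ell_m(X_{\Lambda_m})\prod_{B\subset\Lambda_m\text{ of level }m}g_{r-m}(X_B)^Q .$$
Here $\ell_i(X_{\Lambda_i})$ is the conditional $\mathbf P$-expectation of the weight of $\Lambda_s\setminus\Lambda_i$. By reversibility,
$$\ell_s=1,\qquad\ell_{i-1}=P(g_{r+i}^{Q-1}\ell_i).$$
By Lemma 4.2, $g_{r\pm m}\to g$. In view of (5.1), it suffices to prove that a positive multiple of $\ell_m$ tends to $g$ in $L^2(\gamma)$.

Put $A_j=A[g_j^{Q-1}]$. Then $\ell_i=Sy_i$, where $y_s=1$ and $y_{i-1}=A_{r+i}y_i$. Let $w_j$ be the positive unit eigenvector of $A_j$. The closure of $\{g_j:j\ge1\}$ is a compact set of strictly positive functions. Hence the ratio of the second eigenvalue of $A_j$ to the first is at most some $\beta<1$, and $(1,w_j)\ge c>0$. Moreover $w_j-w_{j-1}\to0$, by Lemma 4.2.

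Let $t_i$ be the tangent of the angle between $y_i$ and $w_{r+i}$, so that $t_s\le1/c$. Applying $A_{r+i}$ multiplies this tangent by at most $\beta$. Replacing $w_{r+i}$ by $w_{r+i-1}$ alters the angle by an amount that tends to zero as $r\to\infty$, uniformly in $i\ge1$. Thus $t_i\le1/c$ implies $t_{i-1}\le\beta t_i+\varepsilon_r$, where $\varepsilon_r\to0$. For large $r$ the bound $1/c$ persists, and
$$t_m\le\beta^{s-m}/c+\varepsilon_r/(1-\beta)\to0 .$$
Finally, $Sg^Q$ is a positive eigenvector of $A[g^{Q-1}]$. So $w_{r+m}$ tends to a multiple of it, and $S(Sg^Q)=g$. ∎

THEOREM 3. *Let $0<b<n$, $N\ge1$, $\eta\ge0$, and let $V$ be any potential.*

*(a) If $z_\infty=0$, then $|\phi_r(1_{\Lambda_0})|\to\infty$ in probability as $r,s\to\infty$, and there is no scaling limit.*

*(b) If $z_\infty>0$, then every sequence on which $r,s\to\infty$ has a subsequence on which $g_r$ tends to a fixed point $g$. Along any such subsequence, $(X,\phi_r)$ converges in law to $(X,O_\theta)$ under $\mathbf P_g$.*

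*In particular every scaling limit is one of the measures $\nu_g$, and is conformally invariant with dimension $(n-b)/2$.*

*Proof.* Part (a) and the first assertion of (b) follow from Lemma 1 and Lemma 4.2. Suppose $g_r\to g$. By Lemma 2 and Lemma 3.1 the family $(X_B,\zeta_B,Y_B)_{B\in T}$ is tight. In any limit of it, $X$ has law $\mathbf P_g$ and $Y_B=\kappa\sum_{C'=B}Y_C$. Since $\eta_j\to\eta_*$, we also have
$$X_B-\kappa X_{B'}=(1-\rho)(Y_B+\zeta_B).\tag{1}$$
Here the $\zeta_B$ are independent, identically distributed, nondegenerate centered Gaussian vectors, and are independent of $Y$.

Fix $B$ of level $k$. Put $\Sigma_j(f)=\kappa^j\sum_Cf(X_C)$, summed over the $Q^j$ balls $C\subset B$ of level $k+j$. Summing (1) over these balls gives
$$\Sigma_j(u)-\rho\,\Sigma_{j-1}(u)=(1-\rho)\Big(Y_B+\kappa^j\sum_C\zeta_C\Big).$$
The term $\kappa^j\sum_C\zeta_C$ has second moment $O(\rho^j)$. Write $u=\theta+\tilde\theta$. The correlations of $\tilde\theta(X_C)$ are proportional to $\kappa^{\rm dist}$, so
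$$\mathbf E_g|\Sigma_j(\tilde\theta)|^2\le\text{const}\cdot\kappa^{2j}Q^j\sum_{i\ge0}Q^i\kappa^{2i}=O(\rho^j).$$
On the other hand $\Sigma_j(\theta)=\kappa^{-k}\int_BO_\theta^{k+j}$, which tends to $\kappa^{-k}O_\theta(1_B)$. Letting $j\to\infty$ we get $\kappa^kY_B=O_\theta(1_B)$. This identifies the limit, and Theorem 5.2 gives its invariance. ∎

The chain $X$ was introduced as an auxiliary object. We now show that the field $\phi$ itself determines the structure found in §5.

PROPOSITION 4. *Let $g$ be any fixed point. Then $\nu_g$ is a scaling limit, is determined by its moments, and determines $g$. It is Gaussian only if $\log g$ is a polynomial of degree at most $2$. Every $O_e$ of dimension less than $n/2$ is almost surely a measurable function of $O_\theta$.*

*Proof.* For $\eta=0$ and $V=-Q\log g$ we have $g_j=g$ for all $j$. So $\nu_g$ is a scaling limit, and (1) holds under $\mathbf P_g$ with $Y_B=\kappa^{-k}O_\theta(1_B)$. Since $g$ is bounded, (1) shows that $Y_B$ has all exponential moments. Hence the moments determine $\nu_g$.

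If $B^{(j)}$ is the $j$-th ancestor of $B$, then (1) and stationarity give, almost surely,
$$X_B=(1-\rho)\sum_{j\ge0}\kappa^j\big(Y_{B^{(j)}}+\zeta_{B^{(j)}}\big).\tag{2}$$
Thus $\nu_g$ determines $m_g$, and $m_g$ is Gaussian if $\nu_g$ is. In turn $m_g$ determines $g$ up to a factor, which is fixed by $\mathcal Rg=g$.

Now fix $Y$, and use (2) to regard $O_e(f)=\limsup_k\int fO_e^k$ as a Borel function of $\zeta$. Let $v:T\to\mathbf R^N$ have finite support. Adding $v_B-\kappa v_{B'}$ to each $\zeta_B$ changes $X$ by $(1-\rho)v$, and so does not change $O_e(f)$. These shifts form a dense subspace of $\ell^2(T;\mathbf R^N)$, because the operator $v\mapsto(\kappa v_{B'})_B$ has norm $\sqrt\rho<1$.

By the Gaussian zero-one law$^{19}$, a measurable function invariant under a dense subspace of the Cameron–Martin space is almost surely constant. So $O_e(f)$ is a function of $Y$ alone. ∎

Composite fields obtained by renormalizing lattice observables are also among the $O_e$.

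PROPOSITION 5. *In the situation of Lemma 2 let $\psi_r(x)=H_r(\phi_r(x))$, where the $H_r$ are real Borel functions. Suppose that every moment of every $\psi_r(1_B)$ stays bounded, and that the limits $c(B,C)=\lim\mathbf E_{r,s}\,\psi_r(1_B)\psi_r(1_C)$ exist. Suppose also that, for some $l\ge1$ and $d<n/2$,*
$$c(\pi^lB,\pi^lC)=q^{2l(d-n)}c(B,C)\qquad(B,C\in T).$$
*Then along a subsequence $(\phi_r,\psi_r)$ converges in law to $(O_\theta,O_e)$, where $Ke=q^{-d}e$.*

*Proof.* For $B\subset\Lambda_s$ of level $k\le r$ write $Q^k\mathbf E_{r,s}(\psi_r(1_B)\mid X_B)=h_{r,k}(X_B)$. The function $h_{r,k}$ does not depend on $B$, and for $k<r$
$$h_{r,k}=g_{r-k}^{-1}\,P\big(g_{r-k-1}^Q\,h_{r,k+1}\big).$$
Fix $k$. Truncating $h_{r,k+1}$ at height $L$ changes $h_{r,k}(X_B)$ by $O(1/L)$ in $L^1(\mathbf P_{r,s})$, and makes the right side a bounded, locally equicontinuous family. By Lemma 2 and a diagonal argument we may therefore assume that $h_{r,k}\to h_k$ in $m_g$-measure for every $k\in\mathbf Z$.

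Lemma 2 and the moment bounds allow us to pass to the limit in expectations. This gives $h_k=Kh_{k+1}$ in $L^2(m_g)$. For distinct children $B,C$ of a ball of level $k$, it also gives
$$Q^{2k+2}c(B,C)=\int h_k^2\,dm_g=\sum_jq^{2kd_j}\Big(\int h_0e_j\,dm_g\Big)^2 .$$
By hypothesis this is a constant times $q^{2kd}$ for $k\in l\mathbf Z$. Letting $k\to\pm\infty$, we see that only terms with $d_j=d$ occur. Thus $e=h_0$ satisfies $Ke=q^{-d}e$, and $h_k=q^{kd}e$.

Let $f$ be a test function and let $k\in l\mathbf Z$ be large. Given the $X_C$ of level at most $k$, the difference
$$\psi_r(f)-\int f(x)\,h_{r,k}(X_{B_k(x)})\,dx$$
is a sum of $O(Q^k)$ independent centered terms. The upper limit of its second moment is $O(Q^kq^{2k(d-n)})$, which tends to zero as $k\to\infty$. The subtracted integral converges in law to $\int fO_e^k$, jointly with $(X,\phi_r)$. Letting $k\to\infty$ completes the proof. ∎

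## 7. Fields with one component

From now on $N=1$. We need a classical fact of Gantmacher and Krein$^{20}$, and recall its proof.

LEMMA 1. *Let $c$ be bounded and almost everywhere positive. The eigenvalues $\mu_0(c)>\mu_1(c)>\dots$ of $A[c]$ are simple. If $v_j$ is an eigenvector for $\mu_j(c)$, then $w_j=Sv_j$ satisfies $P(cw_j)=\mu_j(c)w_j$, has exactly $j$ zeros, and changes sign at each.*

*Proof.* The eigenvalues are those of $w\mapsto P(cw)$ on $L^2(c\,d\gamma)$, whose eigenfunctions are the $w_j$. The $(j+1)$-st exterior power of this operator acts on functions of increasing tuples, with kernel $\det\Gamma(u_i,u'_l)$. This kernel is strictly positive, since $\det(e^{\lambda u_iu'_l/\sigma^2})>0$.

By Perron–Frobenius its top eigenvalue $\mu_0\cdots\mu_j$ is simple, so that $\mu_j>\mu_{j+1}$. Moreover its eigenfunction $\det(w_i(u_l))_{0\le i,l\le j}$ vanishes at no increasing tuple. Hence $w_j$ has at most $j$ zeros.

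Suppose $w_j$ changed sign at only $m<j$ points. The determinant of order $m+1$ formed at these points and a variable point is a combination of $w_0,\dots,w_m$ with the same sign changes. It could not be orthogonal to $w_j$. ∎

The next argument follows the idea of Hale and Raugel$^{21}$ that a single neutral direction cannot prevent convergence.

THEOREM 2. *If $N=1$ and $z_\infty>0$, then $g_j$ converges to a fixed point $g$. Hence $\nu_{r,s}\to\nu_g$ as $r,s\to\infty$ in any manner.*

*Proof.* Put $v_j=Sg_{j-1}^Q$, so that $g_j=Sv_j$ and $v_{j+1}=\Phi(v_j)$, where $\Phi(v)=S((Sv)^Q)$. We work in the closure of $\{v_j\}$ in $L^2(\gamma)$, which is compact. There
$$\Phi(v)-\Phi(v')=A(v,v')(v-v'),\qquad A(v,v')=A\Big[\sum_{i=0}^{Q-1}(Sv)^i(Sv')^{Q-1-i}\Big],$$
and $A(v,v')$ is norm continuous. By Lemma 4.2 the increments $y_j=v_{j+1}-v_j$ tend to zero. So the set $\Omega$ of limit points is compact and connected, and $\Phi$ fixes each of its points. Suppose it has more than one point.

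Take $p\in\Omega$ and put $A=A(p,p)$. Let $\Pi_-,\Pi,\Pi_+$ be its spectral projections for $[0,1)$, $\{1\}$, $(1,\infty)$. By Lemma 1, $\Pi$ has rank at most one. Choose $\delta>0$ so that the spectrum of $A$, apart from $1$, is at distance at least $8\delta$ from $1$. Choose an open neighborhood $\mathcal U$ of $p$ with $\|A(v,v')-A\|\le\delta$ for $v,v'\in\mathcal U$.

If $v\in\mathcal U$, $p'\in\Omega\cap\mathcal U$ and $\Pi v=\Pi p'$, then $y=\Phi(v)-v=(A(v,p')-1)(v-p')$ satisfies
$$\|y\|\ge7\delta\|v-p'\|,\qquad\|\Pi y\|\le\delta\|v-p'\|.\tag{1}$$
In particular $\Pi$ is injective on $\Omega\cap\mathcal U$.

Since $\Omega$ is a nondegenerate continuum, $\Omega\cap\mathcal U$ contains a connected set with more than one point. Its image under $\Pi$ is a nondegenerate interval. Choose $p_0$ in this set above an interior point of the interval. Then choose a ball $\mathcal U_0$ about $p_0$ that projects into the interval, and whose closure lies in $\mathcal U$ but does not contain $\Omega$.

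By (1), $\|\Pi y_j\|\le\|y_j\|/7$ whenever $v_j\in\mathcal U_0$. For large $j$ we then also have $v_{j+1}\in\mathcal U$. Since $y_{j+1}=A(v_{j+1},v_j)y_j$, the numbers $a_j=\|\Pi_+y_j\|-\|\Pi_-y_j\|$ satisfy
$$a_{j+1}-a_j\ge8\delta\big(\|\Pi_+y_j\|+\|\Pi_-y_j\|\big)-2\delta\|y_j\|\ge4\delta\|y_j\|.$$
As $a_j\to0$, the total distance travelled during a visit to $\mathcal U_0$ tends to zero. But the sequence returns arbitrarily close to $p_0$ and leaves $\mathcal U_0$ infinitely often. This is a contradiction. ∎

It remains to produce interacting limits.

THEOREM 3. *Let $k\ge2$ and $n(1-1/k)<b<n$. There is an even fixed point $g$ such that $g-1$ has exactly $2k$ zeros. The conformally invariant scaling limit $\nu_g$ is not Gaussian, and different values of $k$ give different measures.*

*Proof.* The last sentence follows from the first and Proposition 6.4. The hypothesis on $b$ says that $Q\lambda^{2k}>1$. Put
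$$\beta(w)=1+\sum_{i=1}^{Q-1}\max(1+w,0)^i .$$
Then $w\beta(w)$ equals $(1+w)^Q-1$ for $w\ge-1$, and equals $w$ for $w\le-1$. We look for $w=g-1$ as an eigenfunction, with eigenvalue $1$, in Lemma 1 with $c=\beta(w)$ and $j=2k$.

Fix $L>0$. Let $\mathcal C$ be the set of even measurable $c$ with $1\le c\le\beta(L)$. It is convex, and is compact and metrizable in the weak topology of $L^2(\gamma)$. For $c\in\mathcal C$ put $\mu(c)=\mu_{2k}(c)$. The corresponding function in Lemma 1 has the same sign near $+\infty$ and $-\infty$. Normalize it to be negative there and to have maximum $1$, and call it $w_c$. It is even, because the eigenvalue is simple.

Both $\mu(c)$ and $w_c$ depend continuously on $c$, the latter locally uniformly. Indeed, if $c_i\to c$, then unit eigenvectors converge after a choice of signs, and their images under $S$ converge locally uniformly. These images have $2k$ zeros near those of the limit, and hence no others. So their maxima converge as well.

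By the Schauder–Tychonoff theorem, the map
$$(c,t)\mapsto\Big(\beta(tw_c),\ \min\{L,\max\{0,\,t+\mu(c)-1\}\}\Big)$$
of $\mathcal C\times[0,L]$ into itself leaves some $(c,t)$ fixed. If $t=0$, then $c=Q$ and $\mu(c)=Q\lambda^{2k}>1$, so the second coordinate would not be fixed. Thus $t>0$ and $\mu=\mu(c)\ge1$, with $\mu=1$ unless $t=L$. The function $w=tw_c$ satisfies
$$\mu w=P(w\beta(w)).$$

Put $y=\max(-1-w,0)$. We have $w\beta(w)\ge-1-y$, and $\mu\ge1$, so $w\ge-1-Py$. This gives $y\le Py$. The two sides have the same integral, so $y=Py$ and $y$ is constant. As $w$ is positive somewhere, $y=0$. Therefore $g=1+w$ satisfies
$$g\ge0,\qquad\max g=1+t,\qquad g=P\big(1-\mu^{-1}+\mu^{-1}g^Q\big).\tag{2}$$
If $\mu=1$ for some $L$, we are done.

Otherwise $t=L$ for every $L$. Put $m=1+L$ and $a=m^{Q-1}/\mu$. By (2) and Lemma 4.1, $m\ge\mu^{-1}M^{1-Q}m^Q$, that is, $a\le M^{Q-1}$. Moreover
$$g/m=P\big((1-\mu^{-1})/m+a(g/m)^Q\big),\qquad0\le g/m\le1 .$$
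So along a sequence $L\to\infty$ we have $a\to a_\infty$ and $g/m\to h$ locally uniformly, with $h=P(a_\infty h^Q)$. Also
$$c/\mu=a\sum_{i=0}^{Q-1}m^{i+1-Q}(g/m)^i\ \longrightarrow\ c_\infty=a_\infty h^{Q-1}$$
boundedly. Since $\mu_{2k}(c/\mu)=1$, the operator $A[c_\infty]$ has at least $2k+1$ eigenvalues $\ge1$, counted with multiplicity. In particular $c_\infty\ne0$. But then $S(c_\infty h)$ is a positive eigenvector of $A[c_\infty]$ with eigenvalue $1$, so $1$ is the top eigenvalue and is simple. This contradiction proves the theorem. ∎

We have not shown that these are the only non-Gaussian fixed points, nor determined which potentials lead to which. Theorem 6.3 requires neither piece of information.

**The $\phi^4$ field over $\mathbf Q_p^3$.** In our notation, Abdesselam, Chandra and Guadagni$^{10}$ prove the following. Take $W=\mathbf Q_p^3$, $b=(3+\varepsilon)/2$ and $\eta=\eta_*$, with an integer $l$ large and then $\varepsilon>0$ small. There are an even quartic potential $V$ and quadratic polynomials $H_r$ such that all mixed moments of $\phi_r$ and $H_r(\phi_r)$ converge as $r,s\to\infty$ through multiples of $l$. The limiting fields $\phi$ and $N[\phi^2]$ are covariant under dilation by $p^l$, with dimensions $\alpha$ and $d=2\alpha+\varepsilon/3+o(\varepsilon)$. The first is not Gaussian and the second is not zero.

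Convergence of the moments excludes case (a) of Theorem 6.3. Since $d=3/2-\varepsilon/6+o(\varepsilon)<n/2$, Proposition 6.5 applies. Their correlators are therefore the moments of a pair $(O_\theta,O_e)$. It follows that $\phi$ and $N[\phi^2]$ are jointly conformally invariant, and that their correlations are given by locally integrable functions with a convergent operator product expansion. Furthermore $N[\phi^2]$ is a measurable function of $\phi$.

**The case $W=D$.** Since $|x^{-1}-y^{-1}|=|x-y|/(|x||y|)$, the group $G$ contains $PGL_2(D)$ acting by fractional linear maps. In every scaling limit, $|x|^{b-1}\phi(x^{-1})$ thus has the same law as $\phi(x)$ on $D\setminus\{0\}$. For $1-1/k<b<1$ there are at least $k-1$ non-Gaussian limits.

**Coulomb covariance.** For $n=3$ and $b=2$ the free covariance is the Coulomb potential $1/|x-y|$, and Theorem 3 applies with $k=2$. Over every $D$ we obtain a non-Gaussian conformal field theory on $D^3$, the analogue of the three-dimensional Ising fixed point. Among its primary fields are $O_\theta$ and $O_{\tilde\theta}$, of dimensions exactly $1/2$ and $5/2$.

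## References

1. Varadarajan, V. S., *Path integrals for a class of $p$-adic Schrödinger equations*, Lett. Math. Phys. **39** (1997), 97.
2. Polyakov, A. M., *JETP Lett.* **12** (1970), 381.
3. Melzer, E., *Int. J. Mod. Phys. A* **4** (1989), 4877.
4. Dyson, F. J., *Commun. Math. Phys.* **12** (1969), 91. Lerner, E. Yu., and Missarov, M. D., *Theor. Math. Phys.* **78** (1989), 177.
5. Bleher, P. M., and Sinai, Ya. G., *Commun. Math. Phys.* **45** (1975), 247.
6. Koch, H., and Wittwer, P., *Commun. Math. Phys.* **106** (1986), 495; **164** (1994), 627.
7. Felder, G., *Commun. Math. Phys.* **111** (1987), 101.
8. Pinn, K., Pordt, A., and Wieczerkowski, C., *J. Stat. Phys.* **77** (1994), 977; arXiv:hep-lat/9402020.
9. Lerner, E. Yu., and Missarov, M. D., *Lett. Math. Phys.* **22** (1991), 123. Lerner, E. Yu., *Theor. Math. Phys.* **97** (1993), 1259.
10. Abdesselam, A., Chandra, A., and Guadagni, G., *Rigorous quantum field theory functional integrals over the $p$-adics I: anomalous dimensions*, arXiv:1302.5971; statement of results in arXiv:1210.7717, §4.
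11. Abdesselam, A., *Towards three-dimensional conformal probability*, $p$-Adic Numbers Ultrametric Anal. Appl. **10** (2018), 233; arXiv:1511.03180.
12. Zachary, S., *Ann. Probab.* **11** (1983), 894.
13. Harlow, D., Shenker, S. H., Stanford, D., and Susskind, L., *Phys. Rev. D* **85** (2012), 063516; arXiv:1110.0496. See also Hung, L.-Y., Li, W., and Melby-Thompson, C. M., arXiv:1902.01411.
14. Boyd, D. W., *Linear Algebra Appl.* **9** (1974), 95.
15. Zamolodchikov, A. B., *JETP Lett.* **43** (1986), 730. Affleck, I., and Ludwig, A. W. W., *Phys. Rev. Lett.* **67** (1991), 161.
16. Nelson, E., *J. Funct. Anal.* **12** (1973), 211.
17. Paulos, M. F., Rychkov, S., van Rees, B. C., and Zan, B., *Nucl. Phys. B* **902** (2016), 246.
18. Kesten, H., and Stigum, B. P., *Ann. Math. Statist.* **37** (1966), 1463. Abdesselam, A., *Commun. Math. Phys.* **376** (2020), 555.
19. Bogachev, V. I., *Gaussian Measures*, American Mathematical Society, 1998, §2.5.
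20. Gantmacher, F. R., and Krein, M. G., *Oscillation Matrices and Kernels and Small Vibrations of Mechanical Systems*, AMS Chelsea, 2002.
21. Hale, J. K., and Raugel, G., *Z. Angew. Math. Phys.* **43** (1992), 63. See also Brunovský, P., and Poláčik, P., *ibid.* **48** (1997), 976.
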